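\documentclass[oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sm}{\mathsf m}
\newcommand{\sv}{\mathsf v}
\newcommand{\bp}{\mathbf p}
\newcommand{\bd}{\mathbf d}
\newcommand{\ep}{\epsilon}
\newcommand{\msc}{\mu_{\rm sc}}
\newcommand{\mas}{\mu_{\rm as}}

\title{Edge Universality to All Orders for $\beta$-Ensembles with Regular Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain a complete asymptotic expansion for the joint law of the extreme particles at a soft edge of a $\beta$-ensemble. It holds for every $\beta>0$ and every regular analytic potential, with any number of cuts. Each correction is a differential operator with polynomial coefficients applied to the Airy$_\beta$ law. With several cuts, the coefficients are quasi-periodic in the number $N$ of particles. After a recentering, the Tracy--Widom law is approached at rate $N^{-2/3}$ in the uniform norm. For one cut we give the centering and the first correction in closed form, and show that no affine normalization improves the rate. The proof joins a genus expansion, which changes the potential, to the expansion of a discrete dynamical system, which changes $N$.
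\end{abstract}

\maketitle

\section{Introduction}

This paper answers a question about log-gases: how fast, and through which corrections, do the extreme particles approach their universal limit? The \emph{$\beta$-ensemble} with potential $V$ is the probability measure $\PP_N$ on $\R^N$ with density proportional to
\begin{equation}\label{eq:gas}
\prod_{i<j}|\lambda_i-\lambda_j|^{\beta}\prod_{i}e^{-NV(\lambda_i)/\alpha},\qquad \alpha=\frac2\beta .
\end{equation}
For the potentials considered here, the particles fill finitely many intervals, called \emph{cuts}. Near an endpoint $b$ of a cut they fluctuate on the scale $N^{-2/3}$. \emph{Edge universality} says that these fluctuations converge to the Airy$_\beta$ point process, whatever $V$ is. The top point of that process has the Tracy--Widom distribution.

We show that this limit is the first term of a complete expansion in powers of $N^{-1/3}$, in which no new transcendental function appears. In particular, let $\lambda_k$ be the $k$th particle from the edge, and let $F_k$ be the distribution function of the $k$th Airy$_\beta$ point. Then, uniformly in $t\in\R$,
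\begin{equation}\label{eq:rate}
\PP_N\Big(\kappa N^{2/3}\big(\lambda_k-b-\tfrac{\sm}{N}\big)\le t\Big)
=F_k(t)+N^{-2/3}\Big(\frac{2\kappa_1}{5\kappa}\,t^2F_k'(t)+\frac{\kappa^2\sv}{2}\,F_k''(t)\Big)+O(N^{-1}).
\end{equation}
Here $\kappa$ and $\kappa_1$ describe the equilibrium density at $b$. The quantities $\sm$ and $\sv$ are constants when there is one cut, and quasi-periodic functions of $N$ otherwise.

The limit laws go back to Tracy and Widom \cite{TW94} and, for general $\beta$, to Ram\'irez, Rider and Vir\'ag \cite{RRV11}. Universality was proved for $\beta=1,2,4$ and polynomial potentials in \cite{DG07}. For general $\beta$ it was proved in \cite{BEY14,BFG15,KRV16} with one cut and in \cite{Be18} with several; see \cite{BH26} for a recent approach. Among these works, \cite{BFG15} compares smooth edge statistics with those of the Gaussian ensemble, with an error $N^{-1/3}$ up to logarithms. The finer results known to us rely on exact formulas. Johnstone and Ma \cite{JM12} obtained the rate $N^{-2/3}$ for Gaussian ensembles with $\beta=1,2$. Forrester and Trinh \cite{FT19} obtained it for the one-point density of the Gaussian and Laguerre ensembles with even $\beta$; see also \cite{FRS26}. For these two weights, Bornemann \cite{Bo24,Bo26} discovered that the corrections are polynomial combinations of derivatives of the limit law. He proved this through ten orders for $\beta=2$, and derived it under hypotheses for $\beta=1,4$. The closest work on other potentials is that of Liu, Mao and Zhang \cite{LMZ26}, who establish Edgeworth expansions for Gaussian-type and Laguerre-type weights at $\beta=2$. To our knowledge, the true rate of edge universality for general $\beta$ and $V$ was open, as were the existence and the form of an expansion.

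Our strategy resembles that of Ercolani, Lega and Tippings \cite{ELT22}. They observe that the genus expansion of a recurrence coefficient is uniform in the coupling constant. It may therefore be followed while the coupling grows with the index, and rewritten in a fractional gauge. There it meets the expansion of an orbit of a discrete dynamical system, and the unknown coefficients solve a triangular system. In the present work a test function plays the part of the coupling. We prove expansions in $1/N$ whose errors are uniform in the test function, let that function concentrate on the scale $N^{-2/3}$, and solve along the orbit $N\mapsto N+1$ in the gauge $N^{-1/3}$.

Section \ref{sec:two} presents the two expansions. Section \ref{sec:join} puts them in a common gauge and states the main results, Theorems \ref{thm:main} and \ref{thm:uniform}. Section \ref{sec:closed} gives closed forms for one cut and compares them with known cases. Section \ref{sec:concl} discusses what remains open. The proofs are collected in the appendices.

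\section{Two Expansions at the Edge}\label{sec:two}

\subsection{Regular Potentials and the Genus Expansion}

Fix $\beta>0$. Let $V$ be continuous, with $\liminf_{|\lambda|\to\infty}V(\lambda)/(2\log|\lambda|)>1$. Its equilibrium measure $\mu_V$ is the probability measure minimizing $\int V\,d\mu-\iint\log|x-y|\,d\mu\, d\mu$. We call $V$ \emph{regular} if the following hold.
\begin{itemize}
\item The support of $\mu_V$ consists of disjoint cuts $[a_h,b_h]$, $0\le h\le g$, near which $V$ is analytic.
\item On each cut, the density of $\mu_V$ is $\sqrt{(\lambda-a_h)(b_h-\lambda)}$ times a strictly positive analytic function.
\item The function $V-2\int\log|\cdot-y|\,d\mu_V(y)$ attains its minimum only on the cuts.
\end{itemize}
The Gaussian potential $\lambda^2/2$ is regular, and its equilibrium measure is the semicircle law $\msc$ on $[-2,2]$. We write $\E^G_N$ for its expectation and $x_1>x_2>\cdots$ for its particles.

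The cuts may be labelled in any order. We study the edge $b=b_0$; left edges follow by reflection. Define $\kappa>0$ and $\kappa_1$ by
\[
\frac{d\mu_V}{d\lambda}=\frac{\kappa^{3/2}}{\pi}\sqrt{b-\lambda}\,\big(1+\kappa_1(\lambda-b)+\cdots\big).
\]
The Gaussian values are $\kappa=1$ and $\kappa_1=1/8$. Enlarge the cuts slightly to disjoint compact intervals $A_h$, with union $A$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the particles in $A_0$, fix $k\ge1$, and put
\[
t_i=\kappa N^{2/3}(\lambda_i-b),\qquad 1\le i\le k .
\]
If $A_0$ holds fewer than $k$ particles, set the missing ones equal to $\min A_0$. By part (a) below, this convention and the choice of $A$ matter only with exponentially small probability.

Let $p_h$ be the fraction of the particles that lie in $A_h$. Write $\bp=(p_1,\dots,p_g)$, let $\bp^*$ be the corresponding vector of masses of $\mu_V$, and set $\bd=N(\bp-\bp^*)$. We denote by $\PP_{N,\bp}$ the law $\PP_N$ conditioned on all particles lying in $A$ with fractions $\bp$. We use the following results of Borot and Guionnet.

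\begin{proposition}[\cite{BG13,BG24}]\label{prop:BG}
Let $V$ be regular. Statements (b)--(d) hold uniformly for $\bp$ near $\bp^*$.
\begin{enumerate}
\item[(a)] With probability $1-O(e^{-cN})$, all particles lie in any given neighborhood of the cuts, and $\bp$ lies in any given neighborhood of $\bp^*$.
\item[(b)] The minimizer $\mu_\bp$ among measures on $A$ with masses $p_h$ has one cut in each $A_h$, with a density of the form above. Its endpoints and analytic factors depend smoothly on $\bp$.
\item[(c)] Under $\PP_{N,\bp}$, every moment of $\sum_i(z-\lambda_i)^{-1}-N\int(z-\lambda)^{-1}d\mu_\bp$ is bounded in $N$, locally uniformly for $z\in\mathbb C\setminus A$. The sum is over all particles.
\item[(d)] For every $J$, the conditioning event has probability $C_N\exp\big(\sum_{j=-2}^{J}N^{-j}\Phi_j(\bp)+O(N^{-J-1})\big)$. The $\Phi_j$ are smooth, and $\Phi_{-2}$ has a nondegenerate maximum at $\bp^*$.
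\end{enumerate}
\end{proposition}

By (a) and (d), the probability in (d) lies between $ce^{-C|\bd|^2}$ and $Ce^{-c|\bd|^2}$. We call $\bp$ \emph{typical} if $|\bd|\le N^{1/10}$. The other values have total probability $O(N^{-\infty})$, that is, smaller than every power of $1/N$.

Let $\zeta$ be the increasing map that sends $p_0\msc$ to the restriction of $\mu_\bp$ to $A_0$. It is analytic near $[-2,2]$. We write $b(\bp)=\zeta(2)$.

\begin{theorem}[Genus expansion]\label{thm:genus}
There are differential operators $G_j$ in $k$ variables, of order at most $j$, such that
\begin{equation}\label{eq:genus}
\E_{N,\bp}\,\phi\big(\zeta^{-1}(\lambda_1),\dots,\zeta^{-1}(\lambda_k)\big)
=\sum_{j<J}N^{-j}\,\E^G_{Np_0}\big[G_j\phi(x_1,\dots,x_k)\big]+O\big(N^{-J}\|\phi\|_{C^J}\big).
\end{equation}
This holds for every $J$, uniformly over typical $\bp$ and over smooth $\phi$ supported in a fixed small neighborhood of $(2,\dots,2)$. The coefficients of $G_j$ are smooth in $(x,\bp)$ and independent of $N$. Moreover, $G_0=1$ and $G_j1=0$ for $j\ge1$. The parts of order exactly $j$ of the operators $N^{-j}G_j$, with coefficients evaluated at $(2,\dots,2)$, add up to
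\begin{equation}\label{eq:symbol}
\exp\big((\alpha-1)c_1D+\alpha c_2D^2\big),\qquad D=N^{-1}(\partial_1+\dots+\partial_k).
\end{equation}
The numbers $c_1,c_2$ are given by \eqref{eq:c12} and do not depend on $\beta$.
\end{theorem}

\noindent The proof is in Appendix \ref{app:genus}. The name refers to the loop equations used there, which also generate the series that count maps.

\subsection{The Step Expansion}

Theorem \ref{thm:genus} changes the potential but keeps the number of particles in the cut fixed. To reach the limit we regard the Gaussian edge laws as an orbit, with $N$ as discrete time. For $w\in[0,1]$, put
\[
\omega=w(1-w),\qquad \mathcal B\chi=w^2\partial_w(\omega\chi).
\]
Given $\phi$, define functions of $(w,x_1,\dots,x_k)$ by $\Psi_0=\phi$, $\chi_{i,-1}=0$ and
\begin{equation}\label{eq:rec}
\chi_{i,j}=\frac{\partial_i\Psi_j-\alpha\mathcal B\chi_{i,j-1}}{1+\omega(x_i-2)},\qquad
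\Psi_{j+1}=\int_w^1\sum_{i=1}^k\chi_{i,j}\,dw .
\end{equation}
Then $T_j\phi=\Psi_j|_{w=0}$ defines a differential operator of order at most $j$.

\begin{proposition}[Step expansion]\label{prop:step}
For every $J$ and all smooth $\phi$ supported in $[1,3]^k$,
\begin{equation}\label{eq:step}
\E^G_N\,\phi(x_1,\dots,x_k)=\sum_{j<J}N^{-j}\,\E^G_{N-1}\Big[(T_j\phi)\Big(\sqrt{1-1/N}\,(x_1,\dots,x_k)\Big)\Big]+O\big(N^{-J}\|\phi\|_{C^J}\big).
\end{equation}
\end{proposition}

\noindent This is proved in Appendix \ref{app:step}.

\section{Joining the Two Expansions}\label{sec:join}

\subsection{A Common Gauge}

Set $\ep=N^{-1/3}$. If $\phi$ varies on the scale $\ep^2$, the errors in \eqref{eq:genus} and \eqref{eq:step} are $O(\ep^J)$. Both expansions therefore survive at the edge, although their terms are reordered.

Let $\mathcal W$ be the algebra of formal series $\mathcal A=\sum_{j\ge0}\ep^jA_j$, where $A_j$ is a differential operator on $\R^k$ of order at most $j$ with polynomial coefficients. Let $\sE$ and $\sE'$ be expectations on $\R^k$ that depend on $N$. We write $\sE\sim\sE'\mathcal A$ if for each $J$ there is a continuous seminorm $\|\cdot\|$ on Schwartz space with
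\[
\Big|\sE\psi-\sum_{j\le J}\ep^j\,\sE'[A_j\psi]\Big|\le\ep^{J+1}\|\psi\|
\]
for all Schwartz functions $\psi$ and all large $N$. These relations compose: $\sE\sim\sE'\mathcal A$ and $\sE'\sim\sE''\mathcal A'$ imply $\sE\sim\sE''\mathcal A'\mathcal A$.

\begin{lemma}\label{lem:gauge}
\begin{enumerate}
\item[(i)] In \eqref{eq:genus} or \eqref{eq:step}, write the arguments of $\phi$ as $2+c\ep^2t_i$, with $c$ in a compact subset of $(0,\infty)$. The laws of $t$ on the two sides then satisfy $\sE\sim\sE'\mathcal A$, where $\mathcal A\in\mathcal W$ is obtained by Taylor expansion of the coefficients.
\item[(ii)] Let $\vartheta_\ep$ be increasing. Suppose that on $|t|\le\ep^{-1/2}$ the function $\vartheta_\ep(t)-t$ is bounded by $1$ and has an expansion in positive powers of $\ep$, with polynomial coefficients and with remainders polynomially bounded in $t$. If $\sE$ is the image of $\sE'$ under $\vartheta_\ep$ applied to each coordinate, then $\sE\sim\sE'\mathcal C$. Here $\mathcal C\in\mathcal W$ is the Taylor series of $\psi\mapsto\psi\circ\vartheta_\ep$.
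\end{enumerate}
\end{lemma}

\subsection{The Expansion along the Orbit}

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_\beta$ points. These are the negatives of the Dirichlet eigenvalues of $-\partial_y^2+y+\frac{2}{\sqrt\beta}B'(y)$ on the half-line, where $B'$ is white noise. Let $\sE_\infty$ denote the law of the first $k$ points, and $\sE_N^G$ the law of $\big(N^{2/3}(x_i-2)\big)_{i\le k}$. By \cite[Theorem 1.1]{RRV11}, $\sE^G_N\to\sE_\infty$ weakly. We write $\ell_m=\sum_{i\le k}t_i^m\partial_{t_i}$.

\begin{proposition}\label{prop:orbit}
There is a series $\mathcal U^G\in\mathcal W$ with $\sE^G_N\sim\sE_\infty\,\mathcal U^G$, and
\begin{equation}\label{eq:UG}
\mathcal U^G=\exp\Big(\ep\,\frac{1-\alpha}{2}\,\ell_0-\ep^2\Big(\frac{3\alpha}{40}\ell_0^2+\frac1{20}\ell_2\Big)\Big)+O(\ep^3).
\end{equation}
\end{proposition}

\noindent Its coefficients solve a triangular system, obtained by equating this series with the step expansion in the gauge $\ep$.

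\subsection{The Complete Edge Expansion}

Give the shifted lattice $\mathbb Z^g-N\bp^*$ the probability weights proportional to
\begin{equation}\label{eq:theta}
\exp\Big(\tfrac12\,\bd\cdot\nabla^2\Phi_{-2}(\bp^*)\,\bd+\nabla\Phi_{-1}(\bp^*)\cdot\bd\Big).
\end{equation}
The moments of this discrete Gaussian law are quotients of theta series, so they are smooth $\mathbb Z^g$-periodic functions of $N\bp^*$. Oscillations of this kind in multi-cut models were predicted in \cite{BDE00}. Define
\begin{equation}\label{eq:mv}
\begin{aligned}
\sm&=(1-\alpha)\,\zeta'(2)\Big(\frac1{2p_0}-c_1\Big)+\operatorname{Mean}(\nabla b\cdot\bd),\\
\sv&=\alpha\,\zeta'(2)^2\Big(2c_2-\frac{3}{20p_0^2}\Big)+\operatorname{Var}(\nabla b\cdot\bd).
\end{aligned}
\end{equation}
All functions of $\bp$ are evaluated at $\bp^*$. The mean and variance refer to \eqref{eq:theta}, and vanish when $g=0$.

\begin{theorem}\label{thm:main}
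Let $\beta>0$, let $V$ be regular, and let $k\ge1$. There are differential operators $U_j$ on $\R^k$, of order at most $j$ and with polynomial coefficients, such that for every $J$ and every Schwartz function $\psi$,
\[
\E_N\,\psi(t_1,\dots,t_k)=\sum_{j=0}^JN^{-j/3}\,\E\big[U_j\psi(\mathfrak a_1,\dots,\mathfrak a_k)\big]+O\big(N^{-(J+1)/3}\big).
\]
The implied constant is a Schwartz seminorm of $\psi$. The finitely many scalar coefficients of $U_j$ are smooth $\mathbb Z^g$-periodic functions of $N\bp^*$, and are constants when $g=0$. We have $U_0=1$, $U_j1=0$ for $j\ge1$, and
\begin{equation}\label{eq:U12}
U_1=\kappa\,\sm\,\ell_0,\qquad U_2=\frac{\kappa^2(\sm^2+\sv)}{2}\,\ell_0^2-\frac{2\kappa_1}{5\kappa}\,\ell_2 .
\end{equation}
\end{theorem}

\noindent Lemma \ref{lem:gauge}, Proposition \ref{prop:orbit} and Theorem \ref{thm:main} are proved in Appendix \ref{app:join}. For a single particle, the test function can be replaced by an indicator.

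\begin{theorem}\label{thm:uniform}
The function $F_k(t)=\PP(\mathfrak a_k\le t)$ is smooth, and $F_k'$ is a Schwartz function. Under the assumptions of Theorem \ref{thm:main}, there are polynomials $P_{j,i}$ such that for every $J$
\[
\sup_{t\in\R}\Big|\PP_N(t_k\le t)-F_k(t)-\sum_{j=1}^JN^{-j/3}\sum_{i=1}^jP_{j,i}(t)F_k^{(i)}(t)\Big|=O\big(N^{-(J+1)/3}\big).
\]
The $P_{j,i}$ do not depend on $k$, and they depend on $N$ in the same way as the $U_j$. In particular, \eqref{eq:rate} holds.
\end{theorem}

\noindent The proof is in Appendix \ref{app:uniform}.

\section{Closed-form corrections and the rate of convergence}\label{sec:closed}

\subsection{Closed forms for one cut}

Let $g=0$. After an affine change of variable, the cut is $[-2,2]$ and $\mu_V=M\msc$, with $M$ positive and analytic. Then
\[
\kappa=M(2)^{2/3},\qquad \kappa_1=\frac18+\frac{M'(2)}{M(2)} .
\]

\begin{theorem}\label{thm:closed}
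For one cut,
\begin{equation}\label{eq:closed}
\sm=\frac{1-\alpha}{2M(2)}\Big(1+\frac1\pi\int_{-2}^2\frac{M'(x)}{M(x)}\sqrt{\frac{2+x}{2-x}}\,dx\Big),\qquad
\sv=-\frac{\alpha}{20M(2)^2}\Big(3+4\,\frac{M'(2)}{M(2)}\Big).
\end{equation}
Hence the coefficient of $N^{-2/3}$ in \eqref{eq:rate} is
\begin{equation}\label{eq:first}
\frac{2\kappa_1}{5\kappa}\,t^2F_k'(t)-\frac{\alpha}{4\kappa}\Big(\frac{2\kappa_1}5+\frac14\Big)F_k''(t).
\end{equation}
\end{theorem}

The two coefficients in \eqref{eq:first} cannot vanish together, which leads to the following.

\begin{cor}\label{cor:optimal}
Let $\beta>0$ and let $V$ be regular with one cut. For all sequences $u_N>0$ and $b_N\in\R$,
\[
\liminf_{N\to\infty}N^{2/3}\sup_t\big|\PP_N\big(u_N(\lambda_1-b_N)\le t\big)-F_1(t)\big|>0 .
\]
\end{cor}

\noindent Both statements are proved in Appendix \ref{app:closed}.

As an example, take the potential $\lambda^2/2+r\lambda^4/4$, $r\ge0$, which counts 4-valent maps in \cite{ELT22}. Let $z_0>0$ solve $3rz_0^2+z_0=1$. In the variable $\lambda/\sqrt{z_0}$ we have $M(x)=z_0+\frac13(1-z_0)(x^2+2)$. Therefore
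\[
\kappa=(2-z_0)^{2/3},\qquad \sm=\frac{1-\alpha}{2-z_0}\Big(\frac32-\sqrt{\frac{2+z_0}{3(2-z_0)}}\Big),
\]
and \eqref{eq:first} becomes
\[
\frac{2(38-35z_0)\,t^2F_k'(t)-\alpha(34-25z_0)F_k''(t)}{120\,(2-z_0)^{5/3}} .
\]

\subsection{Checks against known cases}

For $M=1$ we find $\sm=\frac12-\frac1\beta$. This is the centering of \cite{JM12} for $\beta=1,2$, and of \cite{FT19} for even $\beta$.

A second check tests the dependence on $M$. The Marchenko--Pastur law with ratio $y^2>1$ has $M(x)=y/(x+y+y^{-1})$. Put $\tau=4y/(1+y)^2$ and $h=N^{-2/3}/(4\kappa)$. Then $\kappa_1=(1-2\tau)/8$, and $N^{-2/3}$ times \eqref{eq:first} equals
\[
h\Big(\frac{1-2\tau}{5}\,t^2F_k'+\alpha\,\frac{\tau-3}{10}\,F_k''\Big).
\]
For $\beta=2$ and $\beta=1$, these are the first entries of Tables 1 and 2 in \cite{Bo26}, which were found by unrelated methods.

\section{Conclusions}\label{sec:concl}

At a regular soft edge, the Airy$_\beta$ law governs every order in $N^{-1/3}$. At each order the potential enters through finitely many numbers, which the recursions in the appendices determine. For one cut, the exact rate of edge universality is $N^{-2/3}$.

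For several cuts we have proved the rate $N^{-2/3}$ and identified its coefficient, but we have not shown that this coefficient is always nonzero. We also do not treat the two ends of one cut jointly, because the deformation in Appendix \ref{app:step} pulls a particle out through the opposite edge. Hard edges and singular edges would require a different reference orbit.

\appendix

\section{Proof of the Genus Expansion}\label{app:genus}

We use Shcherbina's change of variables \cite{Sh14}, followed by loop equations in the manner of \cite{Jo98,BG13}. Interpolations that decouple the cuts appear in \cite{BG24,Be18}. The additional feature here is that an edge observable is carried through the whole recursion.

We write $\nu(f)=\int f\,d\nu$ and $\Delta f(x,y)=(f(x)-f(y))/(x-y)$. The arcsine law on $[-2,2]$ is denoted by $\mas$.

\subsection{Change of variables}

Let $\Omega$ be the disjoint union of $g+1$ copies of a thin convex complex neighborhood of $[-2,2]$. We set $\Delta f(x,y)=0$ when $x$ and $y$ lie in different copies. We allow two choices of a reference potential $W$ and a reference measure $\mu=M\msc$.
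\begin{enumerate}
\item[(I)] On copy $h$, take $W=p_hx^2/2$ and $M=p_h$. This case gives Theorem \ref{thm:genus}.
\item[(II)] For $g=0$, take any regular $W$ with equilibrium measure $M\msc$. This case is used in Appendix \ref{app:closed}.
\end{enumerate}
In both cases, for $x\in(-2,2)$,
\begin{equation}\label{eq:EL}
W'(x)=2\,\mathrm{pv}\!\int\frac{d\mu(y)}{x-y},
\end{equation}
where the integral is over the copy containing $x$.

Let $\zeta$ be the map, increasing on each copy, that sends $\mu$ on copy $h$ to $\mu_\bp$ on $A_h$. For either measure, the mass between a point and an edge, raised to the power $2/3$, is analytic with a simple zero at that edge. Hence $\zeta$ is analytic near $[-2,2]$, with $\zeta'>0$, and it is smooth in $\bp$. Choose $\Omega$ so thin that $\zeta$ is holomorphic and injective on it and $M\ne0$ there. Then choose $A$ so small that $X=\zeta^{-1}(A)$ stays in a compact subset of $\Omega$.

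Let $Q_0$ be the law of independent gases on the components of $X$, with $Np_h$ particles on copy $h$, weight $e^{-NW/\alpha}$ and interaction $|x-y|^\beta$. Let $Q_1$ be the pullback of $\PP_{N,\bp}$ by $\zeta$. Put
\[
L=\sum_{i=1}^N\delta_{x_i}-N\mu ,
\]
which has mass zero on each copy. Define $K(x,y)=\log\Delta\zeta(x,y)$ within a copy, and $K(x,y)=\log|\zeta(x)-\zeta(y)|$ across copies. This kernel extends holomorphically to $\Omega^2$.

Up to a constant, $\alpha\log(dQ_1/dQ_0)$ equals
\[
\sum_{i,j}K(x_i,x_j)+(\alpha-1)\sum_i\log\zeta'(x_i)-N\sum_i(V\circ\zeta-W)(x_i).
\]
The Euler--Lagrange equations for $\mu$ and $\mu_\bp$ show that $V\circ\zeta-W-2\int K(\cdot,y)\,d\mu(y)$ is constant on each copy of $[-2,2]$. By analyticity it is locally constant on $\Omega$. Consequently $Q_1$ is the endpoint of the family
\[
Q_u=Z_u^{-1}e^{uH}Q_0\quad(0\le u\le1),\qquad
H=\frac1\alpha\Big(L^{\otimes2}(K)+(\alpha-1)L(\log\zeta')\Big).
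\]
We write $E_u$ for the expectation under $Q_u$.

\begin{lemma}\label{lem:apriori}
The following hold uniformly in $u$ and in typical $\bp$. There is a random variable $\|L\|$, all of whose moments are bounded, such that $|L^{\otimes r}(f)|\le\|L\|^r\sup|f|$ for $f$ holomorphic on $\Omega^r$. The supremum is over a fixed compact set. Moreover, the probability that some particle leaves a given neighborhood of the copies of $[-2,2]$ is $O(e^{-cN})$.
\end{lemma}

\begin{proof}
Let $\|L\|$ be the integral of $|L((z-\cdot)^{-1})|$ over fixed contours around $X$, one in each copy. Cauchy's formula gives the inequality.

For $u=0$, the moment bound and the last claim follow from Proposition \ref{prop:BG} applied to the reference gases. For $u=1$, the moment bound follows from part (c) and Cauchy's formula in the variable $\lambda$. The last claim follows from part (a), because a typical $\bp$ has probability at least $ce^{-CN^{1/5}}$.

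Jensen's inequality now gives $\log Z_u\ge uE_0H\ge-C$ and $\log Z_1\le E_1H\le C$. Since $e^{uH}\le1+e^H$, we obtain $Q_u\le C(Q_0+Q_1)$. This covers all $u$.
\end{proof}

\subsection{The linearized operator}

For holomorphic $v$, put
\[
\Xi_uv(x)=W'(x)v(x)-2\int\Delta v(x,y)\,d\mu(y)-2u\int v(y)\,\partial_1K(y,x)\,d\mu(y).
\]
On each copy let $Rf(x)=\int\Delta f(x,y)\,d\mas(y)$.

\begin{lemma}\label{lem:inverse}
There is a continuous operator $\Xi_u^{-1}$ on holomorphic functions on $\Omega$, smooth in $(u,\bp)$, such that $\Xi_u\Xi_u^{-1}f-f$ is locally constant. At $u=0$ it is $f\mapsto Rf/M$.
\end{lemma}

\begin{proof}
By \eqref{eq:EL}, $\Xi_0v(x)=2\,\mathrm{pv}\!\int(x-y)^{-1}M(y)v(y)\,d\msc(y)$ on $(-2,2)$. The statement for $u=0$ is therefore the classical inversion of the finite Hilbert transform. It can be checked on $f=(z-x)^{-1}$, for which $Rf=f/\sqrt{z^2-4}$.

It follows that $\Xi_u(Rf/M)=(1-u\mathcal K)f$ up to a locally constant function, where
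\[
\mathcal Kf(x)=2\int Rf(y)\,\partial_1K(y,x)\,d\msc(y)
\]
and the integral is over all copies. The operator $\mathcal K$ is compact on $C^1$ functions on the copies of $[-2,2]$. It maps them continuously to holomorphic functions on $\Omega$.

Suppose that $f=u\mathcal Kf$ with $f$ real. Put $v=Rf/M$ and $\nu=(v\mu)'$. The signed measure $\nu$ has finite logarithmic energy and mass zero on each copy. Integration by parts gives
\[
\Xi_uv(x)=2\int\Big((1-u)\mathbf 1_{\text{same copy}}\log|x-y|+u\log|\zeta(x)-\zeta(y)|\Big)\,d\nu(y).
\]
The left side is locally constant, so its integral against $\nu$ is zero. The logarithmic kernel is strictly negative definite on measures of mass zero. Hence $\nu=0$, so that $v=0$ and $f=u\mathcal Kf=0$.

By the Fredholm alternative, $1-u\mathcal K$ is invertible. We take $\Xi_u^{-1}f=R(1-u\mathcal K)^{-1}f/M$.
\end{proof}

\subsection{Iteration of the loop equation}

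Let $\partial_v=\sum_{i=1}^Nv(x_i)\partial_i$, and let $Y$ be a Lipschitz function of the particles. Integration by parts against the density of $Q_u$ gives
\begin{equation}\label{eq:loop}
\begin{aligned}
E_u\big[L(\Xi_uv)\,Y\big]={}&(\alpha-1)\,E_u\Big[\Big(\mu+\frac LN\Big)\Big(v'+uv\frac{\zeta''}{\zeta'}\Big)\,Y\Big]\\
&+\frac1N\,E_u\Big[L^{\otimes2}\big(\Delta v(x,y)+2uv(x)\partial_1K(x,y)\big)\,Y\Big]+\frac\alpha N\,E_u[\partial_vY].
\end{aligned}
\end{equation}
The term of order $N$ has cancelled, because \eqref{eq:EL} gives $\mu^{\otimes2}(\Delta v)=\mu(W'v)$. To avoid boundary terms, we cut $v$ off near $\partial X$. By Lemma \ref{lem:apriori}, equation \eqref{eq:loop} then holds up to $O(e^{-cN})$ times the Lipschitz norm of $Y$.

Let $x=(x_1,\dots,x_k)$ be the top particles of copy $0$. For $f(y_1,\dots,y_r;x)$ holomorphic in $y$ and smooth in $x$, write
\[
\langle f\rangle=E_u\big[L^{\otimes r}\big(f(\cdot\,;x)\big)\big].
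\]
If $r\ge1$, apply $\Xi_u^{-1}$ in the variable $y_1$ and use \eqref{eq:loop}. Cauchy's formula in $y_1$ reduces this step to the case of a product. In the last term of \eqref{eq:loop}, the derivative either falls on a factor $L$, where $N^{-1}\partial_vL(f)=(\mu+L/N)(vf')$, or falls on $x$. Up to the exponentially small error, we obtain
\begin{equation}\label{eq:iterate}
\langle f\rangle=\langle\mathcal A_0f\rangle+N^{-1}\langle\mathcal A_1f\rangle .
\end{equation}
Here $\mathcal A_0f$ and $\mathcal A_1f$ are finite sums of functions of the same kind as $f$. The operator $\mathcal A_0$ lowers $r$ by one or two and does not differentiate in $x$. The operator $\mathcal A_1$ differentiates at most once in $x$. Both are smooth in $(u,\bp)$ and independent of $N$.

Start from $H\phi(x)$, and repeat \eqref{eq:iterate} until each term either has $r=0$ or carries the factor $N^{-J}$. This takes finitely many steps. Lemma \ref{lem:apriori} bounds the terms of the second kind, so
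\[
E_u[H\phi]=\sum_{j<J}N^{-j}E_u[D_j\phi]+O\big(N^{-J}\|\phi\|_{C^J}\big),
\]
where $D_j$ is a differential operator of order at most $j$. When $\phi=1$, no dependence on $x$ is ever created, so $D_j1$ is a constant. Put $\tilde D_j=D_j-D_j1$, and note that $\tilde D_0=0$. Since $\partial_uE_u\phi$ is the covariance of $H$ and $\phi$,
\[
\partial_uE_u\phi=\sum_{1\le j<J}N^{-j}E_u[\tilde D_j\phi]+O\big(N^{-J}\|\phi\|_{C^J}\big).
\]
Integrating in $u$ and using induction on $J$, we find $E_u\phi=\sum_{j<J}N^{-j}E_0[G_j(u)\phi]+O(N^{-J}\|\phi\|_{C^J})$, with
\begin{equation}\label{eq:Gj}
G_0=1,\qquad G_j(u)=\sum_{i=1}^j\int_0^uG_{j-i}(u')\,\tilde D_i(u')\,du' .
\end{equation}
Removing the restriction of the reference gas to $X$ costs an exponentially small error. Taking $u=1$ proves \eqref{eq:genus}.

It remains to find the parts of top order. For $v=\Xi_u^{-1}f$, define
\[
e_u(f)=v(2)\ \text{ on copy }0,\qquad n_u(f)=\mu\big(v'+uv\zeta''/\zeta'\big).
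\]
A term of order $j$ in $D_j$ arises only when every use of $\mathcal A_1$ differentiates $\phi$. At $x=(2,\dots,2)$, the recursion then either replaces a factor $L$ by $(\alpha-1)n_u+\alpha De_u$, or contracts the two factors $L$ of $H$. The contraction does not involve $D$, so it is removed with $D_01$. The top parts of the $N^{-j}\tilde D_j$ thus add up to
\[
(\alpha-1)\big(2(e_u\otimes n_u)(K)+e_u(\log\zeta')\big)D+\alpha\,(e_u\otimes e_u)(K)\,D^2 .
\]
Top parts multiply commutatively. Hence \eqref{eq:Gj} gives \eqref{eq:symbol}, with
\begin{equation}\label{eq:c12}
c_1=\int_0^1\big(2(e_u\otimes n_u)(K)+e_u(\log\zeta')\big)\,du,\qquad c_2=\int_0^1(e_u\otimes e_u)(K)\,du .
\end{equation}
This completes the proof of Theorem \ref{thm:genus}. \qed

\section{Proof of the Step Expansion}\label{app:step}

We use the model of Dumitriu and Edelman \cite{DE02}. Let $\mathbf T$ be a symmetric tridiagonal $N\times N$ matrix with independent entries. Its diagonal entries are centered Gaussians of variance $\alpha/N$, and $\beta N\,\mathbf T_{i,i+1}^2$ is chi-square with $\beta(N-i)$ degrees of freedom. The eigenvalues $x_i$ of $\mathbf T$ form the Gaussian ensemble. The squared first components $q_i$ of its unit eigenvectors are Dirichlet$(1/\alpha,\dots,1/\alpha)$, independent of the eigenvalues.

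We deform the matrix to $\mathbf T-\theta e_1e_1^{\top}$, with $\theta=(1-w)/w$. Bloemendal and Vir\'ag \cite{BV13} used such rank-one deformations to obtain a linear equation for the limit law. Write $\E_w$ for the expectation of functions of the deformed spectral data.

First-order perturbation theory gives $dx_i/dw=q_i/w^2$. As $w\to0$, the top $k<N$ eigenvalues tend to those of $\mathbf T$ with its first row and column removed. That minor is $\sqrt{1-1/N}$ times the model of size $N-1$. Thus, for smooth $\Psi(w,x)$ supported in $[0,1]\times[1,3]^k$,
\begin{equation}\label{eq:flow}
\E_1\Psi(1,x)-\E_0\Psi(0,x)=\int_0^1\E_w\Big[\partial_w\Psi+\sum_{i\le k}\frac{q_i}{w^2}\,\partial_i\Psi\Big]dw .
\end{equation}
Since $x_i$ increases with $w$, we also have $\int_0^1q_iw^{-2}\,\mathbf 1_{1\le x_i\le3}\,dw\le2$ for every realization.

With respect to the law of $\mathbf T$, the deformed matrix has density
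\[
\varrho=\exp\big(-N(\theta a+\theta^2/2)/\alpha\big),\qquad a=\mathbf T_{11}=\sum_jq_jx_j .
\]
The variable $q_i$ is Beta$(1/\alpha,(N-1)/\alpha)$ and is independent of the ratios of the other weights. With these ratios and the eigenvalues fixed, $(1-q_i)\partial_{q_i}a=x_i-a$. Integration by parts in $q_i$ therefore gives
\[
\E_q\big[q_i(x_i-a)\,\partial_a\varrho\big]=\alpha^{-1}\E_q\big[(Nq_i-1)\varrho\big],
\]
where $\E_q$ averages over the weights only. This is the same as
\[
\E_q\Big[q_i\Big(1+\theta x_i+\theta^2+\frac\alpha N\,\theta\partial_\theta\Big)\varrho\Big]=\frac1N\,\E_q[\varrho].
\]
Now $\theta\partial_\theta=-\omega\partial_w$ and $1+\theta x_i+\theta^2=w^{-2}(1+\omega(x_i-2))$. Multiply by a smooth compactly supported $\chi(w,x)$, average over the eigenvalues, and integrate by parts in $w$. The boundary terms $\omega\,\E_w[q_i\chi]$ vanish at both ends. The result is
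\begin{equation}\label{eq:closure}
\int_0^1\E_w\Big[\frac{q_i}{w^2}\,\mathcal M_i\chi\Big]dw=\frac1N\int_0^1\E_w[\chi]\,dw,\qquad
\mathcal M_i=1+\omega(x_i-2)+\frac\alpha N\mathcal B .
\end{equation}

Take $\Psi=\sum_{j<J}N^{-j}\Psi_j$ and $\chi_i=\sum_{j<J}N^{-j}\chi_{i,j}$. By \eqref{eq:rec},
\[
\mathcal M_i\chi_i-\partial_i\Psi=\alpha N^{-J}\mathcal B\chi_{i,J-1},\qquad
\partial_w\Psi+\frac1N\sum_i\chi_i=N^{-J}\sum_i\chi_{i,J-1}.
\]
Both right sides are $O(N^{-J}\|\phi\|_{C^J})$ and are supported where $x\in[1,3]^k$. By \eqref{eq:closure}, the right side of \eqref{eq:flow} obeys the same bound. Since $\Psi(1,x)=\phi(x)$, this proves Proposition \ref{prop:step}. \qed

\section{Comparison in the Gauge $N^{-1/3}$}\label{app:join}

\begin{proof}[Proof of Lemma \ref{lem:gauge}]
For (i), let $\phi$ be $\psi((x-2)/(c\ep^2))$ times a fixed cutoff that equals $1$ near $(2,\dots,2)$. Since $\psi$ is a Schwartz function, the cutoff changes each term by $O(N^{-\infty})$. The error term is $O(\ep^J\|\psi\|_{C^J})$.

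For multi-indices $m,n$ with $|n|\le j$, the monomial $N^{-j}(x-2)^m\partial_x^n$ is a constant times
\begin{equation}\label{eq:weight}
\ep^{|n|+3(j-|n|)+2|m|}\;t^m\partial_t^n .
\end{equation}
Each power of $\ep$ therefore receives finitely many terms, and the series lies in $\mathcal W$. The Taylor remainders grow polynomially in $t$ and are absorbed by the seminorm.

For (ii), apply Taylor's formula where all $|t_i|\le\ep^{-1/2}$. Elsewhere, monotonicity shows that $\psi\circ\vartheta_\ep$ is $O(N^{-\infty})$, as is each term of its series.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:orbit}]
Proposition \ref{prop:step} and Lemma \ref{lem:gauge} give $\sE_N^G\sim\sE^G_{N-1}\mathcal S$, with $\mathcal S=\mathcal C\mathcal T$. The series $\mathcal C$ is composition with the map between the two edge variables,
\[
t\mapsto2\ep^{-2}\big(\sqrt{1-\ep^3}-1\big)+(1-\ep^3)^{-1/6}t=t-\ep+\frac{\ep^3t}6-\frac{\ep^4}4+O(\ep^6).
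\]
The series $\mathcal T$ sends $\Psi|_{w=1}$ to $\Psi|_{w=0}$ for the formal equation
\[
\partial_w\Psi=-\ep\sum_i\big(1+\ep^2\omega t_i+\alpha\ep^3\mathcal B\big)^{-1}\partial_{t_i}\Psi .
\]

At $\alpha=0$, this equation is transport along $dt/dw=\ep/(1+\ep^2\omega t)$. Its flow from $w=0$ to $w=1$ is
\[
t\mapsto t+\ep-\frac{\ep^3t}6-\frac{\ep^4}{12}+\frac{\ep^5t^2}{30}+O(\ep^6).
\]
So at $\alpha=0$ the series $\mathcal S$ is composition with $t\mapsto t-\ep^4/6+\ep^5t^2/30+O(\ep^6)$, and it lies in $1+\ep^3\mathcal W$.

The terms containing $\alpha$ also lie in $\ep^3\mathcal W$. Since $\Psi=e^{(1-w)\ep\ell_0}\psi+O(\ep^3)$, Duhamel's formula shows that modulo $\ep^6$ they contribute
\[
-\alpha\ep^4\ell_0\int_0^1\big(w^2\omega'-\ep\,w^2\omega\,\ell_0\big)\,dw=\frac\alpha6\,\ep^4\ell_0+\frac\alpha{20}\,\ep^5\ell_0^2 .
\]
Thus $\mathcal S\in1+\ep^3\mathcal W$ and
\[
\mathcal S=1+\ep^4\,\frac{\alpha-1}6\,\ell_0+\ep^5\Big(\frac{\ell_2}{30}+\frac{\alpha\ell_0^2}{20}\Big)+O(\ep^6).
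\]

Put $\ep'=(N-1)^{-1/3}=\ep(1-\ep^3)^{-1/3}$. We solve
\begin{equation}\label{eq:match}
\mathcal U^G(\ep)=\mathcal U^G(\ep')\,\mathcal S(\ep),\qquad \mathcal U^G=1+\sum_{j\ge1}\ep^jU^G_j .
\end{equation}
The coefficient of $\ep^{j+3}$ expresses $\frac j3U_j^G$ through the earlier $U_i^G$, as an operator of order at most $j$. This triangular system has a unique solution. Its first terms are $U_1^G=\frac{1-\alpha}2\ell_0$ and $U_2^G=\frac12(U_1^G)^2-\frac1{20}\ell_2-\frac{3\alpha}{40}\ell_0^2$, which is \eqref{eq:UG}.

Fix $J\ge3$, and let $\mathcal V_N$ be the inverse series of $\mathcal U^G$, truncated after $\ep^J$. By \eqref{eq:match},
\[
\sE^G_N[\mathcal V_N\psi]-\sE^G_{N-1}[\mathcal V_{N-1}\psi]=O(\ep^{J+1}\|\psi\|).
\]
Also, $\sE_N^G[\mathcal V_N\psi]\to\sE_\infty\psi$. Summing the differences gives $\sE^G_N[\mathcal V_N\psi]=\sE_\infty\psi+O(\ep^{J-2}\|\psi\|)$. Now replace $\psi$ by the truncation of $\mathcal U^G\psi$. Since $J$ is arbitrary, the proposition follows.
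\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition on a typical $\bp=\bp^*+\ep^3\bd$. Put $\ep_0=(Np_0)^{-1/3}$ and $s_i=\ep_0^{-2}(\zeta^{-1}(\lambda_i)-2)$. By Theorem \ref{thm:genus}, Lemma \ref{lem:gauge}(i) and Proposition \ref{prop:orbit}, the law of $s$ is $\sim\sE_\infty\,\mathcal U^G(\ep_0)\,\mathcal G$. Here $\mathcal G$ is the series \eqref{eq:genus} in the gauge $\ep$. By \eqref{eq:weight} and the identity $G_j1=0$, it agrees with \eqref{eq:symbol} modulo $\ep^3$.

Next we pass from $s$ to $t=\kappa\ep^{-2}(\zeta(2+\ep_0^2s)-b)$. Near the edge,
\[
\big(\tfrac{3\pi}2\,\mu_V([\lambda,b])\big)^{2/3}=\kappa(b-\lambda)\big(1+\tfrac25\kappa_1(\lambda-b)+\cdots\big).
\]
Comparison with the same formula for $p_0\msc$ gives $\kappa\zeta'(2)=p_0^{2/3}$ at $\bp^*$, and
\[
t=s+\ep\kappa\,\nabla b\cdot\bd+\Big(\frac{\ep_0^2}{20}-\frac{2\kappa_1}{5\kappa}\ep^2\Big)s^2+O(\ep^3).
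\]
Lemma \ref{lem:gauge}(ii) applies to this map. We also expand every smooth function of $\bp$ about $\bp^*$. This yields an expansion of the conditional law of $t$ whose coefficients are polynomials in $\bd$ and whose remainders are polynomially bounded in $\bd$.

Modulo $\ep^3$, the three series involved commute. To the same order, $D=\ep\kappa\zeta'(2)\ell_0$ and $\ep_0=\ep\kappa\zeta'(2)/p_0$. Their product is therefore
\begin{equation}\label{eq:cond}
\exp\Big(\ep\kappa(\sm_0+\nabla b\cdot\bd)\,\ell_0+\ep^2\Big(\frac{\kappa^2\sv_0}2\ell_0^2-\frac{2\kappa_1}{5\kappa}\ell_2\Big)\Big)+O(\ep^3),
\end{equation}
where $\sm_0$ and $\sv_0$ are the first summands in \eqref{eq:mv}.

Finally we average over $\bd$. By Proposition \ref{prop:BG}(d), the probability of a typical $\bd$ is proportional to \eqref{eq:theta} times an asymptotic series $1+\sum_{j\ge1}N^{-j}\pi_j(\bd)$. The $\pi_j$ are polynomials, and the remainders are polynomially bounded. The normalization is fixed by the total mass, which is $1-O(N^{-\infty})$. Extending the sums to the whole lattice costs $O(N^{-\infty})$.

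The averaged coefficients are thus polynomials in the moments of \eqref{eq:theta}. Averaging \eqref{eq:cond} gives \eqref{eq:U12}. Every series used fixes the constant function, so $U_j1=0$ for $j\ge1$.
\end{proof}

\section{From Test Functions to Distribution Functions}\label{app:uniform}

We use the rigidity of the Gaussian ensemble \cite[Theorem 2.4]{BEY14}. Define $\gamma_j$ by $\msc([\gamma_j,2])=j/N$. For each $\eta>0$ there is $c>0$ such that, for large $N$ and outside an event of probability at most $e^{-N^c}$,
\begin{equation}\label{eq:rigid}
|x_j-\gamma_j|\le N^{-2/3+\eta}\min(j,N+1-j)^{-1/3}\qquad\text{for all }j .
\end{equation}
Let $\rho_N$ be the density of $t_k$ restricted to the event that all particles lie in $A$ and $\bp$ is typical. This event has probability $1-O(N^{-\infty})$.

\begin{lemma}\label{lem:smooth}
For every small $\eta>0$ and every $l\ge0$, we have $\rho_N^{(l)}(t)=O(N^{6\eta(l+1)})$ on $|t|\le N^\eta+1$.
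\end{lemma}

\begin{proof}
We work under $Q_1$ in case (I). Put $n=Np_0$, and use the variables $s_j=n^{2/3}(x_j-2)$ on copy $0$. On the range considered, the map from $s$ to $t$ is close to the identity and has bounded derivatives. It therefore suffices to treat $s_k$.

Let $\mathcal R$ be the event that rigidity holds on every copy. By Lemma \ref{lem:apriori} and the bound $Z_1\ge e^{-C}$,
\[
Q_1(\mathcal R^c)\le Q_1(H>N^{c/2})+Ce^{N^{c/2}}Q_0(\mathcal R^c)=O(N^{-\infty}).
\]
Let $v$ be a cutoff with bounded derivatives, equal to $1$ on $|s|\le2N^\eta$ and supported in $|s|\le3N^\eta$. Put $\partial_v=\sum_{j\le n}v(s_j)\partial_{s_j}$. For $\psi$ supported in $|s|<2N^\eta$, integration by parts gives
\[
E_1\psi^{(l)}(s_k)=(-1)^lE_1\big[\psi(s_k)\,(\partial_v+B)^l1\big],
\]
where
\[
B=\sum_jv'(s_j)+\frac1\alpha\sum_{i\ne j}\Delta v(s_i,s_j)-\frac1\alpha\sum_j\big(2n^{1/3}+n^{-1/3}s_j\big)v(s_j)+\partial_vH .
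\]
The quantity $(\partial_v+B)^l1$ is always bounded by a power of $N$, so $\mathcal R^c$ is negligible.

On $\mathcal R$, each $s_j$ is within $N^\eta$ of its classical location $\sigma_j\asymp-j^{2/3}$. The particles with $j>N^{3\eta}$ thus lie far outside the support of $v$. For $|s|\le3N^\eta$,
\[
\sum_{j>N^{3\eta}}\frac1{s-s_j}=\sum_{j\ge1}\frac1{|\sigma_j|}+O(N^\eta)=n^{1/3}\!\int\frac{d\msc(x)}{2-x}+O(N^\eta)=n^{1/3}+O(N^\eta),
\]
and the $s$-derivatives of this sum are bounded. The contribution of these particles to $B$ therefore cancels the term $2n^{1/3}$.

Also, $|L(f)|\le CN^\eta\|f\|_{C^1}$ on $\mathcal R$, so all partial derivatives of $H$ of positive order are $O(N^\eta)$. Hence $B$ and its partial derivatives in the first $N^{3\eta}$ variables are $O(N^{6\eta})$. Only these variables occur in $\partial_v$, so $(\partial_v+B)^l1=O(N^{6\eta l})$ on $\mathcal R$.

It follows that on $|s|<2N^\eta$ the $l$th derivative of the law of $s_k$ is a measure of total variation $O(N^{6\eta l})$. This holds for every $l$, and the lemma follows.
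\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
We begin with an interpolation statement. Suppose that $r_N$ satisfies the bounds of Lemma \ref{lem:smooth} for all small $\eta$, and that $|\int r_N\psi|\le\ep^{J+1}\|\psi\|$ for some Schwartz seminorm. We claim that for each $i$ and all sufficiently small $\eta$,
\begin{equation}\label{eq:interp}
r_N^{(i)}(t)=O(\ep^{J+1/2})\qquad\text{on }|t|\le N^\eta .
\end{equation}
To see this, mollify on the scale $N^{-7\eta}$, using a compactly supported kernel whose moments of orders $1,\dots,l-1$ vanish. The mollified derivative is $O(\ep^{J+1}N^{C\eta})$, where $C$ depends only on $i$ and the seminorm. The mollification error is $O(N^{6\eta(i+1)-\eta l})$. Choosing first $\eta$ small and then $l$ large proves \eqref{eq:interp}.

Apply \eqref{eq:interp} with $J=0$ to $\rho_{2N}-\rho_N$, and sum over dyadic $N$. This shows that $\mathfrak a_k$ has a smooth density $\rho$, each derivative of which grows at most polynomially.

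Next, $\mathfrak a_k$ has moments of all orders. For the upper tail, use $\mathfrak a_k\le\mathfrak a_1$ and \cite[Theorem 1.3]{RRV11}, which states that
\begin{equation}\label{eq:tail}
\PP(\mathfrak a_1>t)=\exp\big(-\tfrac23\beta t^{3/2}(1+o(1))\big)\qquad(t\to\infty).
\end{equation}
For the lower tail, apply the min--max principle with $k$ fixed trial functions of disjoint supports. This bounds $-\mathfrak a_k$ by the maximum of $k$ Gaussian variables. Thus $\int_t^{t+1}\rho$ decays faster than any power of $|t|$. Interpolation with the polynomial bounds on the derivatives shows that $\rho$ is a Schwartz function.

All our constructions treat the $k$ variables alike, and none introduces a variable that is absent from $\psi$. So on functions of $t_k$ alone, $U_j$ acts as an operator $\sum_{i=1}^ju_{j,i}(t)\partial_t^i$ that does not depend on $k$. By Theorem \ref{thm:main}, estimate \eqref{eq:interp} applies to
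\[
r_N=\rho_N-\rho-\sum_{j=1}^J\ep^j\sum_{i=1}^j(-\partial_t)^i(u_{j,i}\,\rho).
\]
For small $\eta$, the integral of $|r_N|$ over $|t|\le N^\eta$ is therefore $O(\ep^J)$. The correction terms are Schwartz functions of integral zero. It follows that $\PP_N(|t_k|>N^\eta)=O(\ep^J)$. Integrating, we obtain uniformly on $\R$
\[
\PP_N(t_k\le t)=F_k(t)-\sum_{j=1}^J\ep^j\sum_{i=1}^j(-\partial_t)^{i-1}(u_{j,i}F_k')(t)+O(\ep^J).
\]
Using this with $J+1$ in place of $J$ gives the stated error. Formula \eqref{eq:rate} follows from \eqref{eq:U12} on replacing $t$ by $t+\ep\kappa\sm$.
\end{proof}

\section{The Constants for One Cut}\label{app:closed}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
The constants $\sm$ and $\sv$ are determined by the asymptotics, because $F_1'$ and $F_1''$ are nonzero. Repeating the derivation of \eqref{eq:cond} with a reference gas of type (II) therefore gives
\begin{equation}\label{eq:cocycle}
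\sm_V=\zeta'(2)\big(\sm_W+(\alpha-1)c_1\big),\qquad \sv_V=\zeta'(2)^2\big(\sv_W+2\alpha c_2\big).
\end{equation}
The potentials $V_\tau=(1-\tau)x^2/2+\tau V$, $0\le\tau\le1$, are regular, with $M_\tau=1-\tau+\tau M$. We drop the index $\tau$, use a dot for $\partial_\tau$, and write $l=\log M$.

Apply \eqref{eq:cocycle} to the pair $V_\tau,V_{\tau+\delta}$. Then $\zeta=x+\delta\xi+O(\delta^2)$, where $\xi=(x^2-4)\gamma$ with $\gamma$ analytic, and $K=\delta\,\Delta\xi+O(\delta^2)$. The transport equation $\dot\mu=-(\xi\mu)'$ reads
\[
\dot l=-\xi'-\xi l'-x\gamma .
\]
In particular,
\begin{equation}\label{eq:ldot}
\dot l(2)=-6\gamma(2),\qquad \dot l'(2)=-10\gamma'(2)-\big(3+4l'(2)\big)\gamma(2).
\end{equation}

For any analytic $f$, the function $(R\otimes R)\Delta f(x,y)$ is the divided difference of $f$ at the nodes $2,-2,x,y$. This is immediate for $f=(z-x)^{-1}$, and follows in general from Cauchy's formula. Hence $(R\otimes R)\Delta\xi=\Delta\gamma$. Put $\hat\gamma(x)=\Delta\gamma(x,2)$. At $u=0$,
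\[
e_0(f)=\frac{Rf(2)}{M(2)},\qquad n_0(f)=\msc\big((Rf)'-l'Rf\big).
\]
Letting $\delta\to0$ in \eqref{eq:cocycle} and \eqref{eq:c12}, we obtain the linear equations
\begin{equation}\label{eq:ode}
\dot\sv=8\gamma(2)\,\sv+\frac{2\alpha\gamma'(2)}{M(2)^2},\qquad
\dot\sm=4\gamma(2)\,\sm+\frac{\alpha-1}{M(2)}\,\Gamma,\qquad
\Gamma=2\msc(\hat\gamma'-l'\hat\gamma)+R\xi'(2).
\end{equation}
By \eqref{eq:UG}, the formulas \eqref{eq:closed} hold at $\tau=0$. It remains to check that they solve \eqref{eq:ode}. For $\sv=-\frac\alpha{20}e^{-2l(2)}(3+4l'(2))$, this follows directly from \eqref{eq:ldot}.

For $\sm$, we use $2\,d\msc=(4-x^2)\,d\mas$ and two identities obtained by integration by parts:
\[
\mas(xf)=2\msc(f'),\qquad \mas\big((x+2)f'\big)=2Rf(2).
\]
The second shows that the proposed formula is $\sm=(1-\alpha)e^{-l(2)}\big(\frac12+Rl(2)\big)$. Together they give
\[
R(x\gamma)(2)=\gamma(2)+2\msc(\hat\gamma'),\qquad R(\xi l')(2)=2\gamma(2)\,Rl(2)-2\msc(l'\hat\gamma).
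\]
Therefore $R\dot l(2)=-\Gamma-2\gamma(2)\big(\frac12+Rl(2)\big)$. Combined with \eqref{eq:ldot}, this is the equation for $\sm$ in \eqref{eq:ode}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:optimal}]
Write $F=F_1$, and write \eqref{eq:first} as $at^2F'+a'F''$, where $(a,a')\ne(0,0)$. Suppose that the distance is $o(N^{-2/3})$ along a subsequence. By \eqref{eq:rate}, there are $\delta_N$ and $\delta_N'$ such that, uniformly in $t$,
\[
F\big((1+\delta_N)t+\delta_N'\big)-F(t)=N^{-2/3}\big(at^2F'+a'F''\big)+o(N^{-2/3}).
\]
This forces $\delta_N,\delta'_N\to0$. Since $F'$ and $tF'$ are linearly independent, both sequences are $O(N^{-2/3})$. Along a further subsequence we obtain $at^2F'+a'F''=(\delta t+\delta')F'$ for some constants $\delta,\delta'$.

If $a'=0$, then $a\ne0$ and $F'$ vanishes identically, which is impossible. If $a'\ne0$, then $F'$ is the exponential of a polynomial of degree at most three. Being integrable, it is a Gaussian density. This contradicts \eqref{eq:tail}.
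\end{proof}

\end{document}
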